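# The Dirichlet problem for Kähler metrics of prescribed scalar curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Dirichlet problem for the Kähler scalar curvature equation, in which the potential and the volume form are prescribed on the boundary. The boundary may be arbitrary if a subsolution exists. The boundary data may be arbitrary if the boundary is strictly pseudoconvex and the scalar curvature lies below an explicit threshold. In particular, every Kähler class on a compact Kähler manifold with nonempty boundary contains metrics of constant scalar curvature, and every strictly pseudoconvex domain in $\mathbb C^n$ carries scalar-flat Kähler metrics with arbitrary boundary data. The proof builds on N. Q. Le's boundary Hölder estimate for the linearized real Monge–Ampère equation.

## 1. Introduction

Let $M$ be the closure of a relatively compact domain, with nonempty smooth boundary, in a Kähler manifold of complex dimension $n\ge2$. Let $\omega$ be the Kähler form. Function spaces on $M$ are taken up to the boundary. We write
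$$dd^c=i\partial\bar\partial,\qquad \omega_u=\omega+dd^cu,\qquad S(\omega)=\operatorname{tr}_\omega\operatorname{Ric}(\omega).$$
Given a function $S$ on $M$ and $\varphi,\psi\in C^\infty(\partial M)$, we study the problem
$$\omega_u>0,\quad S(\omega_u)=S\ \text{ on }M,\qquad u=\varphi,\quad \omega_u^n=e^\psi\omega^n\ \text{ on }\partial M.\tag{1.1}$$
If $L$ denotes the Laplacian of $\omega_u$, this is the Dirichlet problem for the system
$$\omega_u^n=e^G\omega^n,\qquad LG=\operatorname{tr}_{\omega_u}\operatorname{Ric}(\omega)-S.\tag{1.2}$$

### Previous results

*The real problem.* The real counterpart of (1.1) is the second boundary value problem for the Abreu and prescribed affine mean curvature equations. On uniformly convex domains it was solved in increasing generality by Trudinger–Wang [TW], Le [L1], Chau–Weinkove [CW] and Le [L2]. These proofs rest on the Caffarelli–Gutiérrez theory [CG], and so on convexity. For the linearized complex equation, Xu [X] proved an interior Hölder estimate in a perturbative setting.

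*Closed manifolds.* Chen–Cheng [CC] proved a priori estimates for (1.2) on closed manifolds in terms of the entropy and $\sup|S|$. Lu–Seyyedali [LS] extended them to $S\in L^p$ for large $p$, and Li–Zhang–Zheng [LZZ] to $p>n$. On domains, [CC] gives interior estimates that assume high integrability of the metric and its inverse.

*A given volume form.* The Dirichlet problem for the first equation of (1.2) alone was solved by Caffarelli–Kohn–Nirenberg–Spruck [CKNS] on strictly pseudoconvex domains. Guan [G] and Guan–Li [GL] solved it under a subsolution condition. Recently Huang–Zhang [HZ] proved global $C^{2,\alpha}$ estimates on strictly pseudoconvex domains for $G\in C^\alpha$. All these estimates need a modulus of continuity for $G$, which in (1.2) is an unknown.

To my knowledge, solvability of (1.1) was open outside Kähler–Einstein, symmetric and perturbative situations, even for $S=0$ on the unit ball of $\mathbb C^2$.

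### New results

Throughout the paper, $2n<p<\infty$.

**Theorem A (arbitrary boundary).** *Suppose there are $\underline u\in C^\infty(M)$ and $\lambda\in\mathbb R$ such that*
$$\omega_{\underline u}>0,\quad \operatorname{Ric}(\omega_{\underline u})\ge\lambda\omega_{\underline u}\ \text{ on }M,\qquad \underline u=\varphi,\quad \omega_{\underline u}^n\ge e^\psi\omega^n\ \text{ on }\partial M.$$
*Then for every $S\in L^p(M)$ with $S\le n\lambda$, problem (1.1) has a solution $u\in W^{4,p}(M)$. If $S$ is smooth, so is $u$.*

For $\varphi=\psi=0$ one can always take $\underline u=0$. Hence **every Kähler class on $M$ contains a metric of constant scalar curvature $s$, for every sufficiently negative $s$**. No convexity of the boundary and no stability condition is needed.

**Theorem B (arbitrary boundary data).** *Let $\partial M$ be strictly pseudoconvex.*

1. *Let $\kappa\ge0$ be such that $\operatorname{Ric}(\omega)+\kappa\omega+dd^c\theta\ge0$ for some $\theta\in C^\infty(M)$. Then the conclusion of Theorem A holds for all $\varphi,\psi$ and all $S\in L^p(M)$ with $S\le-n\kappa$.*
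2. *Suppose $M$ carries a smooth strictly plurisubharmonic function, for example $M\subset\mathbb C^n$. Then one may take $\kappa=0$. Moreover, for constant $S$, problem (1.1) is solvable for all boundary data if and only if $S\le0$.*

Both theorems follow from an a priori estimate in which $S$ has no sign.

**Theorem C.** *Let $u\in C^6(M)$ satisfy $\omega_u>0$ and $u|_{\partial M}=0$. Assume either that $u\ge0$ or that $\partial M$ is strictly pseudoconvex. Suppose $G=\log(\omega_u^n/\omega^n)$ satisfies*
$$G\le K,\qquad |LG|\le f+K\operatorname{tr}_{\omega_u}\omega,\qquad G=\psi\ \text{ on }\partial M,$$
*where $\|f\|_{L^p(M)}+\|\psi\|_{C^2(M)}\le K$. Then*
$$C^{-1}\omega\le\omega_u\le C\omega,\qquad \|u\|_{W^{4,p}(M)}\le C,$$
*where $C$ depends only on $(M,\omega)$, $p$ and $K$.*

We make no claim about uniqueness or about the range $n<p\le2n$.

### Method

The key idea of [L1] is that the Aleksandrov–Bakelman–Pucci (ABP) estimate uses only the determinant of the coefficient matrix. Applied on small boundary caps, it gives Hölder continuity *at boundary points* before any uniform ellipticity is known. This is then glued to an interior estimate that degenerates near the boundary.

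We use this idea in three steps.

1. It shows that $G-\psi$ vanishes on $\partial M$ to order $\alpha=1-n/p>1/2$.
2. The classical boundary Hessian estimate needs a bound on $\nabla G$. We avoid this by putting $(G-\psi)^2$ into a new barrier. The resulting error carries the factor $G-\psi$, so a second cap argument gains the exponent $2\alpha>1$. This is the main new step.
3. We glue the boundary estimate to a weighted interior estimate and obtain global Hölder continuity of $G$. Integral estimates of Chen–Cheng type replace the convex geometry used in [L1].

## 2. Notation and tools

In Sections 2–6 we assume the hypotheses of Theorem C with $u\ge0$. We may also assume $f\ge1$. Positive constants $c,C$ depend only on $(M,\omega),p,K$. We use holomorphic charts of uniform size with uniform bounds.

Let $g$ and $h$ be the metrics of $\omega$ and $\omega_u$. For real functions put
$$Lv=h^{i\bar j}v_{i\bar j},\qquad \langle\partial v,\partial v'\rangle=\operatorname{Re}\big(h^{i\bar j}v_iv'_{\bar j}\big),\qquad |\partial v|^2=\langle\partial v,\partial v\rangle .$$
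The corresponding objects for $g$ are $\Delta_g$, $\langle\,,\rangle_g$ and $|\cdot|_g$. Norms $\|\cdot\|_q$ refer to $\omega^n$. Integrals refer to $\omega_u^n$ unless another measure is shown. Thus $\int vLv'=-\int\langle\partial v,\partial v'\rangle$ when $v|_{\partial M}=0$. Set
$$\sigma=\operatorname{tr}_\omega\omega_u,\quad \tau=\operatorname{tr}_{\omega_u}\omega,\quad P=|\partial G|^2,\quad F=G-\psi,\quad \alpha=1-\tfrac np .$$
Then
$$Lu=n-\tau,\qquad \tau\ge ne^{-G/n}\ge c,\qquad \tau^{-1}|\partial v|^2\le|\partial v|_g^2\le\sigma|\partial v|^2 .$$

Fix a smooth function $\delta\le 1$ on $M$ that is positive in the interior and equals the $g$-distance to $\partial M$ near $\partial M$. Since $\Delta_gu>-n$, the maximum principle gives
$$0\le u\le C\delta.\tag{2.1}$$

Besides linear elliptic theory [GT], we use three known results.

**ABP estimate** [GT, Theorem 9.1]. In a chart, the real coefficient matrix of $L$ has determinant $4^{-2n}(\det h)^{-2}\ge c$. Let $D$ be an open subset of the interior of $M$ contained in a chart. If $v\in C^2(D)\cap C(\overline D)$ and $Lv\ge-f_1$ in $D$, then
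$$\sup_Dv\le\sup_{\partial D}v+C\operatorname{diam}(D)\,\|f_1\|_{L^{2n}(D)}.\tag{2.2}$$

**Aubin–Yau inequality** (see [Y]). There is $C_1=C_1(M,\omega)$ such that
$$L\log\sigma\ge\sigma^{-1}\Delta_gG-C_1\tau.\tag{2.3}$$

**Concave equations** [CaC, Sa, SS]. Let $\mathcal F$ be concave and uniformly elliptic. Bounded solutions of $\mathcal F(D^2U)=f_1$, with $f_1$ Hölder continuous, satisfy local $C^{2,\gamma}$ estimates for some $\gamma>0$. These hold in the interior, and up to any smooth boundary portion on which $U$ has smooth Dirichlet data.

We will also use the elementary bound
$$\|(f-\Lambda)_+\|_{2n}^{2n}\le\Lambda^{2n-p}\|f\|_p^p\qquad(\Lambda>0).\tag{2.4}$$

## 3. The volume form and the gradient

**Lemma 3.1.** *Suppose $0<v\in C^2(M)$ satisfies $v\le C$ on $\partial M$ and $Lv\ge v(\tau+cv^{1/n}-Cf)$. Then $v\le C'$ on $M$.*

*Proof.* Let $m=\max v$. We may assume $m>2\max_{\partial M}v$. Take a chart $\{|z|<r\}$ centred at a maximum point, and let
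$$D=\{x\in M:|z|<r,\ v>m/2\}.$$
The closure of $D$ misses $\partial M$. Fix a uniform $a>0$ with $aL|z|^2\le\tau/2$ and $ar^2\le1/2$.

The function $v/m-a|z|^2$ equals $1$ at the centre and is at most $1-ar^2$ on $\partial D$. In $D$ it satisfies
$$L(v/m-a|z|^2)\ge-C(f-c'm^{1/n})_+ .$$
By (2.2), $ar^2\le C\|(f-c'm^{1/n})_+\|_{2n}$. By (2.4), this bounds $m$. ∎

**Proposition 3.2.** *We have $|G|\le C$ and $|\partial u|_g\le C$.*

*Proof.* The function $v=e^{-G-(K+2)u}$ satisfies $Lv\ge v(2\tau-Cf)$, and $\tau\ge nv^{1/n}$. Lemma 3.1 gives $G\ge-C$.

For the gradient we use the test function of [CC]. Put $w=|\partial u|_g^2$. At a point, take $g$-normal coordinates in which $h=\operatorname{diag}(\mu_i)$, and set
$$E=\sum_{i,k}\frac{|u_{ik}|^2}{\mu_i}+\sum_i\frac{(\mu_i-1)^2}{\mu_i}\ \ge\ \sigma-2n .$$
Since $\sum_i\mu_i^{-1}u_{i\bar ik}=G_k$, we have
$$w_i=\sum_ku_{ik}u_{\bar k}+(\mu_i-1)u_i,\qquad Lw\ge E+2\langle\partial G,\partial u\rangle_g-Cw\tau.\tag{3.1}$$
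Let $A=-G+u^2/2-Bu$ and $v=e^A(1+w)$. Then
$$e^{-A}Lv=(1+w)(LA+|\partial A|^2)+Lw+2\langle\partial A,\partial w\rangle .$$
Insert (3.1) and discard the square $\sum_{i,k}\mu_i^{-1}|u_{ik}+A_iu_k|^2$. This gives
$$\begin{aligned}e^{-A}Lv&\ge(1+w)LA+|\partial A|^2-2\langle\partial A,\partial u\rangle+2\langle\partial(G+A),\partial u\rangle_g-Cw\tau\\&\ge(1+w)LA-2Bw-Cw\tau,\end{aligned}$$
with $C$ independent of $B$. Also
$$LA\ge(B-u-K)\tau+|\partial u|^2-f-nB.$$
For a large uniform $B$ we obtain $Lv\ge v(2\tau+|\partial u|^2-Cf)$. By the arithmetic–geometric mean inequality,
$$\tau+|\partial u|^2=\operatorname{tr}_{\omega_u}(\omega+i\partial u\wedge\bar\partial u)\ge n\big(e^{-G}(1+w)\big)^{1/n}\ge cv^{1/n}.$$
By (2.1), $v$ is bounded on $\partial M$, so Lemma 3.1 applies. ∎

From now on $\omega_u^n$ and $\omega^n$ are comparable, and
$$\sigma\ge c,\qquad \sigma\le C\tau^{n-1},\qquad \tau\le C\sigma^{n-1}.\tag{3.2}$$

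## 4. The ABP estimate on boundary caps

We first recall Guan's barrier [G]. On the collar $\{\delta\le\varepsilon/(2N)\}$ let $b_0=u+\varepsilon\delta-N\delta^2$. Choose $\varepsilon$ so that $\varepsilon|L\delta|\le\tau/4$. Then
$$Lb_0\le n-\tfrac34\tau-2N|\partial\delta|^2 .$$
For large $N$, the arithmetic–geometric mean inequality gives $\tau/4+2N|\partial\delta|^2\ge cN^{1/n}\ge n$. Hence $Lb_0\le-\tau/2$. By (2.1), $\varepsilon\delta/2\le b_0\le C\delta$.

Fix $x_0\in\partial M$ and a chart centred at $x_0$. Choose a uniform $r$ such that $\Omega=M\cap\{|z|\le r\}$ lies in the collar. For a large uniform $A$, the function $b=Ab_0+|z|^2$ satisfies
$$Lb\le-\tau,\qquad \delta+|z|^2\le b\le C(\delta+|z|^2)\qquad\text{on }\Omega .\tag{4.1}$$

The next lemma is a weighted and iterated form of [L1, Proposition 2.1].

**Lemma 4.1.** *Let $\beta\in\{0,\alpha\}$. Suppose $v\in C^2(\Omega)$ satisfies*
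$$v\le C\ \text{ on }\Omega,\qquad v\le0\ \text{ on }\Omega\cap\partial M,\qquad Lv\ge-C(\tau+\delta^\beta f).$$
*Then $v\le C'b^\alpha$ if $\beta=0$, and $v\le C'b$ if $\beta=\alpha$.*

*Proof.* After subtracting a multiple of $b$, we may assume $Lv\ge-C\delta^\beta f$. For $0<t\le r^2$ put
$$D_t=\{b<t\}\cap\operatorname{int}\Omega,\qquad m(t)=\sup_{D_t}v_+ .$$
On $D_t$ we have $|z|\le t^{1/2}$ and $\delta\le t$. By Hölder's inequality, $\|f\|_{L^{2n}(D_t)}\le Ct^{1/2-n/p}$.

The function $v-m(t)b/t$ is nonpositive on $\partial D_t$, and its image under $L$ is at least $-Ct^\beta f$. So (2.2) gives
$$v\le m(t)\,b/t+Ct^{\alpha+\beta}\quad\text{on }D_t .$$
Therefore
$$\frac{m(t/2)}{t/2}\le\frac{m(t)}t+Ct^{\alpha+\beta-1}.$$
Sum over dyadic $t$. If $\beta=0$, we get $m(t)\le Ct^\alpha$, because $\alpha<1$. If $\beta=\alpha$, we get $m(t)\le Ct$, because $2\alpha>1$. ∎

We have $|LF|\le f+C\tau$ and $F|_{\partial M}=0$. Apply the lemma to $\pm F$ with $\beta=0$, taking for $x_0$ a nearest boundary point. This gives
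$$|F|\le C\delta^\alpha\quad\text{on }M.\tag{4.2}$$

## 5. The metric on the boundary

**Proposition 5.1.** *We have $\sigma\le C$ on $\partial M$.*

Keep $x_0$, $\Omega$ and $b$ as above. Choose a smooth $g$-orthonormal frame $e_1,\dots,e_n$ of $(1,0)$-fields on $\Omega$ such that $e_a\delta=0$ for $a<n$ and $e_n\delta$ is real.

### Step 1: $|h(e_a,\bar e_l)|\le C$ at $x_0$ for $a<n$ and all $l$

Let $X_1,\dots,X_{2n-2}$ be the real and imaginary parts of $e_1,\dots,e_{n-1}$, and let $X_{2n-1}=\operatorname{Im}e_n$. These fields are tangent to $\partial M$. So the functions $\xi_j=X_ju$ are bounded and vanish on $\partial M$. Put
$$|\xi|^2=\sum_{j=1}^{2n-1}\xi_j^2,\qquad Q=\sum_{j=1}^{2n-1}|\partial\xi_j|^2 .$$
We claim that
$$|L\xi_j-X_jG|\le C\big(\tau+\sqrt{\tau Q}\big).\tag{5.1}$$
To see this, write $\xi_j=2\operatorname{Re}(a^ku_k)$ with smooth coefficients $a^k$. Then
$$L(a^ku_k)=a^kLu_k+u_kLa^k+h^{i\bar l}a^k_iu_{k\bar l}+h^{i\bar l}a^k_{\bar l}\,\partial_iu_k .$$
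Differentiating $\det h=e^G\det g$ gives $Lu_k=G_k+O(\tau)$. The second and third terms are $O(\tau)$, by Proposition 3.2 and the identity $u_{k\bar l}=h_{k\bar l}-g_{k\bar l}$.

For the last term, express $u_k$ through the functions $e_au=\bar e_au+2i(\operatorname{Im}e_a)u$, $1\le a\le n$. This shows that $\partial_iu_k$ is a bounded term plus a combination, with bounded coefficients independent of $i$, of the $u_{i\bar m}$ and the $\partial_i\xi_{j'}$. The first two kinds of terms contribute $O(\tau)$, and the last contributes $O(\sqrt{\tau Q})$. This proves (5.1).

Next, $\partial_{\bar l}(e_au)=e_a^kh_{k\bar l}+O(1)$. For $a<n$, the real and imaginary parts of $e_au$ are among the $\xi_j$. Taking $h$-norms gives $|e_a|_h^2\le C(Q+\tau)$. Since $|e_aG|\le|e_a|_h\sqrt P$, (5.1) yields
$$|L\xi_j|\le C(Q+P+\tau)\qquad(j\le2n-2).\tag{5.2}$$

We now construct a barrier that absorbs $Q$ and $P$. For every $j$, including $j=2n-1$, we have $|X_jG|\le C\sqrt{\sigma P}$. Recall that $\sigma\le E+2n$. By (5.1),
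$$L|\xi|^2=2Q+2\sum_j\xi_jL\xi_j\ge Q-C|\xi|\sqrt{EP}-C(P+\tau).$$
By (3.1) and the bound on $w$,
$$Lw\ge\tfrac12E-C(P+\tau),\qquad |\partial w|^2\le CE .$$
So for $B\ge1$, with $C$ independent of $B$,
$$\begin{aligned}L\big((B+w)|\xi|^2\big)&\ge BQ+\tfrac12|\xi|^2E-C|\xi|\sqrt{EQ}-CB|\xi|\sqrt{EP}-CB(P+\tau)\\&\ge(B-C)Q-CB^2(P+\tau).\end{aligned}\tag{5.3}$$
By (4.2),
$$L(F^2)=2|\partial F|^2+2FLF\ge P-C\tau-C\delta^\alpha f.\tag{5.4}$$
Set
$$W=(B+w)|\xi|^2+B'F^2 .$$
Choose first $B$ and then $B'$ large. Then (5.2)–(5.4) give
$$L(W\pm\xi_j)\ge-C(\tau+\delta^\alpha f)\qquad(j\le2n-2).$$
The functions $W\pm\xi_j$ are bounded and vanish on $\partial M$. Lemma 4.1 with $\beta=\alpha$ gives $W\pm\xi_j\le Cb$. Since $W\ge0$, it follows that $|\xi_j|\le Cb\le C|z|$.

Thus all first derivatives of $e_au$, $a<n$, are bounded at $x_0$. This proves Step 1.

### Step 2: $h(\zeta,\bar\zeta)\ge c$ for $g$-unit vectors $\zeta\in T^{1,0}_{x_0}\partial M$

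This is the barrier argument of [CKNS, G]. We include it to show that no derivative of $G$ is needed.

Let $\rho=-\delta$, extended smoothly across $\partial M$. Let $m$ be the inner normal derivative of $u$ at $x_0$, so $0\le m\le C_0$ by (2.1). Let $\ell=\rho_{i\bar j}\zeta^i\bar\zeta^j$. Since $u|_{\partial M}=0$,
$$h(\zeta,\bar\zeta)=1-m\ell .$$
We may therefore assume $\ell\ge1/(2C_0)$.

Choose holomorphic coordinates $z=(z_1,y)$ centred at $x_0$, with $\partial_1=\zeta$ there. After a quadratic change of coordinates, $\rho(z_1,0)=\ell|z_1|^2+O(|z_1|^3)$. Hence, for a small uniform $r'$,
$$|z_1|^2\le C|y|\quad\text{on }\Omega'=M\cap\{|z|\le r'\}.\tag{5.5}$$

Let $\phi$ be a local potential of $\omega$. There is a real affine function $l(z_1)$, with bounded coefficients and $l(0)=1/\ell$, such that the Taylor series of $\phi-l\rho$ has no terms $z_1\bar z_1$, $z_1^2\bar z_1$ or $z_1\bar z_1^2$. By subtracting a pluriharmonic polynomial from $\phi$, we also remove all holomorphic and antiholomorphic terms of degree at most $3$. Then
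$$\phi-l\rho=2\operatorname{Re}\sum_{j\ge2}a_jz_1\bar z_j+O\big(|y|^2+|z_1|^2|y|+|z_1|^4\big)$$
with bounded $a_j$. By (5.5), the error is $O(|y|^2)$ on $\Omega'$.

Let $q=B^{-1}\sum_{j\ge2}|a_jz_1+Bz_j|^2$. For a large uniform $B$, we have $\phi+u\le q$ on $\Omega'\cap\partial M$. We also have $\phi+u\le q-1$ on $\Omega'\cap\{|z|=r'\}$, because $|y|\ge c$ there.

We claim that $\phi+u\le q+\varepsilon\rho$ on $\Omega'$ for a small uniform $\varepsilon>0$. This holds on $\partial\Omega'$. At a positive interior maximum of the difference we would have
$$0<(h_{i\bar j})\le(q_{i\bar j})+C\varepsilon I.$$
The matrix $(q_{i\bar j})$ is bounded and has rank $n-1$, so $\det h\le C\varepsilon$. For small $\varepsilon$ this contradicts $G\ge-C$, and the claim follows.

Both sides of the claimed inequality vanish at $x_0$. Their inner normal derivatives therefore satisfy $m-1/\ell\le-\varepsilon$. Hence $h(\zeta,\bar\zeta)\ge\varepsilon\ell\ge c$.

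### Step 3: the remaining entry

At $x_0$, let $h'$ be the tangential block of $h$ in the frame $(e_a)$, and let $\eta$ be the column of mixed entries. By Steps 1 and 2,
$$h(e_n,\bar e_n)=e^G/\det h'+\eta^*(h')^{-1}\eta\le C .$$
This proves Proposition 5.1. ∎

## 6. Global estimates

By Stokes' theorem and Propositions 3.2 and 5.1, $\int(n-\tau)=\int Lu$ is bounded. Also $\int|\partial F|^2=-\int FLF$. Hence
$$\int(\tau+P)\le C.\tag{6.1}$$

### 6.1. Two integral inequalities

Put $q=2n/(2n-1)$. The following Sobolev inequality is in the spirit of Tian–Wang [TiW].

**Lemma 6.1.** *Let $Z$ be Lipschitz, with $Z\ge Z_0$ on $M$ and $Z=Z_0$ near $\partial M$, for a constant $Z_0\ge0$. Then*
$$\|Z\|_{2q}^2\le C\int\big(|\partial Z|^2+\tau Z^2\big).$$

*Proof.* Let $Y$ be Lipschitz, with compact support in a smooth open set $D$ that lies in a chart and in the interior of $M$. Given a smooth $f_1\ge0$ with $\|f_1\|_{2n}\le1$, solve $Lv=f_1$ in $D$ with $v|_{\partial D}=0$. By (2.2), $|v|\le C$. Moreover,
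$$\int Y^2e^vf_1=-\int e^v\big(2Y\langle\partial Y,\partial v\rangle+Y^2|\partial v|^2\big)\le\int e^v|\partial Y|^2 .$$
By duality, $\|Y\|_{2q}^2\le C\int|\partial Y|^2$. Apply this to $Y=\chi_j(Z-Z_0)$ for a fixed partition of unity $(\chi_j)$. The lemma follows, since $|\partial\chi_j|^2\le C\tau$ and $Z_0^2\le C\int\tau Z^2$. ∎

The next inequality is a version, with boundary, of the integral method of [CH, CC]. Let $\Phi\in C^2(M)$ and $k\ge1$. Put $v=\log\sigma+\Phi$, take a constant $v_0>\max_{\partial M}v$, and set
$$Z=e^{k\max(v,v_0)},\qquad Z_0=e^{kv_0},\qquad \eta=Z^2-Z_0^2,\qquad P_0=\sigma^{-1}|\partial G|_g^2\le P .$$

**Lemma 6.2.** *We have*
$$\frac1k\int|\partial Z|^2+\int\eta\Big(L\Phi-\sigma^{-1}\langle\partial\Phi,\partial G\rangle_g\Big)\le\int Z^2(2kP_0+C_1\tau).$$

*Proof.* The function $\eta\ge0$ vanishes near $\partial M$, and $\int\eta Lv=-\frac2k\int|\partial Z|^2$. So (2.3) gives
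$$\frac2k\int|\partial Z|^2+\int\eta L\Phi\le C_1\int\tau Z^2-\int\frac\eta\sigma\Delta_gG .$$
Recall that the measure is $e^G\omega^n$. Integrating by parts with respect to $g$,
$$-\int\frac\eta\sigma\Delta_gG=\int\frac1\sigma\big\langle\partial\eta-\eta\,\partial v+\eta\,\partial G+\eta\,\partial\Phi,\ \partial G\big\rangle_g .$$
We have $|\partial\eta-\eta\,\partial v|\le2Z|\partial Z|$. So the terms not involving $\partial\Phi$ contribute at most
$$\int\big(2Z|\partial Z|\sqrt{P_0}+Z^2P_0\big)\le\frac1k\int|\partial Z|^2+2k\int Z^2P_0 .\qquad∎$$

### 6.2. Integrability of the metric

**Proposition 6.3.** *For every $k<\infty$, we have $\|\sigma\|_k+\|\tau\|_k\le C_k$.*

*Proof.* Take $\Phi=-aG-Bu$ with $a=2k+1$ and $B=aK+C_1+1$. By Proposition 5.1, we may take $|v_0|\le C_k$. Since $|\partial u|_g\le C$ and $\sigma\ge c$,
$$\begin{aligned}L\Phi-\sigma^{-1}\langle\partial\Phi,\partial G\rangle_g&\ge(C_1+1)\tau-af-nB+aP_0-CB\sqrt{P_0}\\&\ge(C_1+1)\tau+2kP_0-C_kf .\end{aligned}$$
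Insert this in Lemma 6.2 and use $\eta=Z^2-Z_0^2$ and (6.1). We get
$$\int\big(|\partial Z|^2+\tau Z^2\big)\le C_k+C_k\int fZ^2 .$$
By Hölder's inequality,
$$\int fZ^2\le\Lambda\int Z^2+C\|(f-\Lambda)_+\|_{2n}\|Z\|_{2q}^2 .$$
For large $\Lambda$, depending on $k$, the last term is absorbed by (2.4) and Lemma 6.1. Thus
$$\int\tau Z^2\le C_k'+C_k'\int Z^2 .$$
On the set $\{\tau\le2C_k'\}$ the function $Z$ is bounded, by (3.2). On its complement the last integral is absorbed by the left side. So $\int\tau Z^2\le C_k$, which bounds $\|\sigma\|_{2k}$. The bound for $\tau$ follows from (3.2). ∎

### 6.3. Global Hölder continuity of the volume form

**Proposition 6.4.** *We have $\|F\|_{C^{1/6}(M)}\le C$.*

*Proof.* We first prove a weighted interior estimate for the quantity $V=e^{G/2}P$ introduced in [CC]. In $h$-normal coordinates, Bochner's formula reads
$$LP=\sum_{i,j}\Big(|G_{ij}|^2+|G_{i\bar j}|^2+\big(\operatorname{Ric}(\omega)_{i\bar j}-G_{i\bar j}\big)G_{\bar i}G_j\Big)+2\langle\partial LG,\partial G\rangle .$$
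Furthermore,
$$e^{-G/2}LV=LP+\langle\partial G,\partial P\rangle+\tfrac14P^2+\tfrac12P\,LG,$$
$$\langle\partial G,\partial P\rangle=\sum_{i,j}\big(\operatorname{Re}(G_{ij}G_{\bar i}G_{\bar j})+G_{i\bar j}G_{\bar i}G_j\big).$$
The two terms $G_{i\bar j}G_{\bar i}G_j$ cancel. Discarding the squares $|G_{ij}+\frac12G_iG_j|^2$ and $|G_{i\bar j}|^2$, we obtain
$$LV\ge2e^{G/2}\langle\partial LG,\partial G\rangle-C(f+\tau)V.\tag{6.2}$$

Put $\Theta=f+\tau/\delta^2$. Then $|LG|\le C\Theta$ and $|\partial\delta|\le C\delta\,\Theta^{1/2}$. By Proposition 6.3, $\int\delta^{2p}\Theta^p\le C$. Noting that $p>4$, set
$$I=\int\delta^{2p}V^{p-3}|\partial V|^2,\qquad J=\int\delta^{2p}V^p .$$
We claim that $J\le C$. We may assume $J\ge1$. Hölder's inequality gives
$$\int\delta^{2p}V^{p-s}\Theta^s\le CJ^{1-s/p}\qquad(0<s<p).\tag{6.3}$$

Multiply (6.2) by $\delta^{2p}V^{p-2}$ and integrate by parts. With $\chi=\delta^{2p}V^{p-2}e^{G/2}$, the derivative of $LG$ is removed by the identity
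$$-\int\chi\langle\partial LG,\partial G\rangle=\int LG\,\big(\chi LG+\langle\partial\chi,\partial G\rangle\big).$$
The result is
$$I\le C\int\delta^{2p}\Big[\big(V^{p-2}\Theta^{1/2}+V^{p-5/2}\Theta\big)|\partial V|+V^{p-1}\Theta+V^{p-2}\Theta^2\Big].$$
By the Cauchy–Schwarz inequality and (6.3), $I\le CJ^{1-1/p}$.

On the other hand, since $G$ is bounded,
$$\begin{aligned}J&\le C\int\delta^{2p}V^{p-1}|\partial G|^2\\&=-C\int G\Big(\delta^{2p}V^{p-1}LG+\big\langle\partial(\delta^{2p}V^{p-1}),\partial G\big\rangle\Big)\\&\le C\big(J^{1-1/p}+J^{1-1/(2p)}+\sqrt{IJ}\big)\le CJ^{1-1/(2p)}.\end{aligned}$$
This proves $J\le C$.

Now $\delta|\partial G|_g\le\sigma^{1/2}\,\delta P^{1/2}$ and $2p>4n$. So Proposition 6.3 bounds $\delta F$ in $W^{1,4n}(M)$. By Morrey's inequality,
$$\|\delta F\|_{C^{1/2}(M)}\le C.\tag{6.4}$$

Finally we glue (6.4) to the boundary estimate, as in [L1]. Let $x,y\in M$ be at distance $t\le1$. If $\delta(x)\le t^{1/3}$, then (4.2) gives $|F(x)|+|F(y)|\le Ct^{1/6}$. If $\delta(x)>t^{1/3}$, then
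$$\delta(x)|F(x)-F(y)|\le|(\delta F)(x)-(\delta F)(y)|+|F(y)|\,|\delta(x)-\delta(y)|\le Ct^{1/2}.$$
In both cases $|F(x)-F(y)|\le Ct^{1/6}$. ∎

### 6.4. Proof of Theorem C when $u\ge0$

Let $0<\varepsilon<1$. Cut $F$ off at distance $c\varepsilon^6$ from $\partial M$ and mollify at a comparable scale. By Proposition 6.4, this gives a smooth $F_\varepsilon$, vanishing on $\partial M$, with
$$|F-F_\varepsilon|\le\varepsilon,\qquad \|F_\varepsilon\|_{C^2}\le C\varepsilon^{-12}.$$
Put $Y=F-F_\varepsilon$. For Lipschitz $Z$,
$$\begin{aligned}\int Z^2|\partial Y|^2&=-\int Y\big(Z^2LY+2Z\langle\partial Z,\partial Y\rangle\big)\\&\le\varepsilon\int Z^2|LY|+\tfrac12\int Z^2|\partial Y|^2+2\varepsilon^2\int|\partial Z|^2 .\end{aligned}$$
Since $P\le2|\partial Y|^2+C\varepsilon^{-24}\tau$, it follows that
$$\int Z^2P\le8\varepsilon^2\int|\partial Z|^2+C\varepsilon^{-24}\int(f+\tau)Z^2.\tag{6.5}$$

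Apply Lemma 6.2 with $\Phi=0$ and a uniform $v_0$. Then $Z=\Sigma^k$, where $\Sigma=\max(\sigma,e^{v_0})$. Using (6.5) with $\varepsilon=1/(8k)$, we get
$$\int|\partial Z|^2\le Ck^{26}\int(f+\tau)Z^2,$$
with $C$ independent of $k$. Let $p'=p/(p-1)$, so that $p'<q$. Lemma 6.1 and the bound $\|f+\tau\|_p\le C$ give
$$\|\Sigma\|_{2kq}\le(Ck^{26})^{1/(2k)}\|\Sigma\|_{2kp'} .$$
Iterate with $k=(q/p')^j$, $j\ge0$. This yields $\|\Sigma\|_\infty\le C\|\Sigma\|_{2p'}\le C$. Hence $C^{-1}\omega\le\omega_u\le C\omega$.

For the higher estimates we follow the reduction of Y. Wang [W]. In a chart, let $U=\phi+u$, where $\phi$ is a potential of $\omega$. Then
$$\log\det(U_{i\bar j})=\inf_{C^{-1}I\le A\le CI}\big\{A^{i\bar j}U_{i\bar j}-\log\det A-n\big\},$$
where $A$ ranges over Hermitian matrices. The right side is a concave, uniformly elliptic function of the real Hessian $D^2U$. The left side is bounded in $C^{1/6}$, and $U=\phi$ on $\partial M$. The result on concave equations in Section 2 gives $\|u\|_{C^{2,\gamma}(M)}\le C$.

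Now $L$ is uniformly elliptic with Hölder coefficients, so $\|G\|_{W^{2,p}}\le C$. In particular, $G$ is bounded in $C^{1,1-2n/p}$. Differentiate the Monge–Ampère equation along vector fields tangent to $\partial M$. Apply first the Schauder estimates and then the $W^{3,p}$ estimates, recovering the purely normal derivatives from the equation each time. This gives $\|u\|_{W^{4,p}}\le C$. ∎

## 7. Theorem C for strictly pseudoconvex boundary

There is a smooth plurisubharmonic defining function $\rho\le0$ on $M$ that is strictly plurisubharmonic on a closed collar of $\partial M$. To obtain it, take a defining function that is strictly plurisubharmonic near $\partial M$. Compose it with a convex nondecreasing function that is the identity near $0$ and is constant below a small negative level.

We first bound $u$ by Yau's iteration [Y]. Multiply the identity
$$(1-e^G)\omega^n=-dd^cu\wedge\sum_{j=0}^{n-1}\omega^j\wedge\omega_u^{n-1-j}$$
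by $u|u|^{2k-2}$ and integrate by parts. Since $G\le K$,
$$\int\big|\partial|u|^k\big|_g^2\,\omega^n\le Ck\int|u|^{2k-1}\omega^n\qquad(k\ge1).$$
The case $k=1$ and the Poincaré inequality bound $\|u\|_2$. Moser iteration with the Sobolev inequality of $g$ then gives $|u|\le C$.

For a large uniform $A$, we have $A\rho\le u$ outside the collar and $\omega_{A\rho}^n>e^K\omega^n$ in the collar. By the maximum principle, $u\ge A\rho$ on $M$.

Replace $\omega$ by $\omega_{A\rho}$ and $u$ by $u-A\rho\ge0$. This changes $G$ and $\psi$ by a fixed smooth function. The hypotheses of Theorem C persist with a larger $K$, so Section 6.4 applies. ∎

## 8. Existence

We need solvability of the Monge–Ampère equation (compare [CKNS, GL]). The form we need follows from Theorem C.

**Lemma 8.1.** *Let $\kappa\ge0$ and $H\in C^{4,1/2}(M)$. Assume either that $H\le0$ or that $\partial M$ is strictly pseudoconvex. Then*
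$$\omega_u>0,\qquad \omega_u^n=e^{\kappa u+H}\omega^n,\qquad u|_{\partial M}=0$$
*has a unique solution $u\in C^{6,1/2}(M)$. The map $H\mapsto u$ is continuous, and bounded on bounded sets. If $H\le0$, then $u\ge0$.*

*Proof.* Replace $H$ by $tH$, $0\le t\le1$. For $t=0$ the solution is $u=0$. The linearization $L-\kappa$ is invertible under Dirichlet conditions, which gives openness and continuous dependence. The comparison principle gives uniqueness, and $u\ge0$ if $H\le0$.

In all cases $u\le C$, because $\Delta_gu>-n$. So $G=\kappa u+tH$ satisfies $G\le C$ and $|LG|\le\kappa n+C\tau$. Theorem C, with $\psi=tH$, and the Schauder estimates give closedness and the bound. ∎

### Proof of Theorem A

We use a fixed point scheme of the kind used in [TW]. Replacing $\omega$ by $\omega_{\underline u}$, we may assume
$$\varphi=0,\qquad \psi\le0,\qquad \operatorname{Ric}(\omega)\ge\lambda\omega .$$
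Extend $\psi$ smoothly to $M$, and put $\kappa=\max(-\lambda,0)$. Suppose first that $S$ is smooth.

Let $\mathcal C=\{H\in C^{4,1/2}(M):H\le0\}$. For $H\in\mathcal C$, let $u\ge0$ be given by Lemma 8.1. Define $TH$ as the solution of the linear problem
$$L(TH)=\operatorname{tr}_{\omega_u}\big(\operatorname{Ric}(\omega)+\kappa\omega\big)-S-n\kappa,\qquad TH|_{\partial M}=\psi.\tag{8.1}$$

The right side of the equation is at least $(\lambda+\kappa)(\tau-n)$. If $\lambda\le0$, this quantity is zero. If $\lambda>0$, then $\kappa=0$ and $\tau\ge ne^{-H/n}\ge n$, so it is nonnegative. By the maximum principle, $TH\le0$. Thus $T$ maps $\mathcal C$ to itself. It is continuous and compact, by Lemma 8.1 and the Schauder estimates.

Suppose $H=tTH$ with $H\in\mathcal C$ and $0\le t\le1$. Then $G=H+\kappa u$ satisfies
$$G\le C,\qquad |LG|\le|S|+C+C\tau,\qquad G|_{\partial M}=t\psi .$$
Theorem C gives
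$$C^{-1}\omega\le\omega_u\le C\omega,\qquad \|u\|_{W^{4,p}}\le C,\tag{8.2}$$
where $C$ depends on $S$ only through $\|S\|_p$. Applying the Schauder estimates alternately to the two equations gives $\|H\|_{C^{4,1/2}}<R$, with $R$ independent of $t$.

By Schauder's fixed point theorem, the map
$$H\mapsto\min\big(1,\,R/\|TH\|_{C^{4,1/2}}\big)\,TH$$
has a fixed point in $\{H\in\mathcal C:\|H\|_{C^{4,1/2}}\le R\}$. By the choice of $R$, this point satisfies $H=TH$. Since $Lu=n-\tau$, equation (8.1) becomes (1.2). So $u$ solves (1.1), and it is smooth by elliptic regularity.

For $S\in L^p$, take smooth $S_j\le n\lambda$ converging to $S$ in $L^p$. The corresponding solutions satisfy (8.2) uniformly. A subsequence converges weakly in $W^{4,p}$ and strongly in $C^3$. The scalar curvature is affine in the fourth derivatives of $u$, so the limit solves (1.1). ∎

### Proof of Theorem B

**(1)** Let $\rho$ be as in Section 7. Extend $\varphi$ smoothly with support in the collar, and add a large multiple of $\rho$. This gives a Kähler potential with boundary values $\varphi$. After changing $\omega$, $\theta$ and $\psi$ accordingly, we may assume $\varphi=0$.

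Let $A=\max_{\partial M}(\psi+\theta)$. By Lemma 8.1 and elliptic regularity, there is a smooth $\underline u$ with $\omega_{\underline u}>0$ and
$$\omega_{\underline u}^n=e^{\kappa\underline u-\theta+A}\omega^n,\qquad \underline u|_{\partial M}=0 .$$
Then $\omega_{\underline u}^n\ge e^\psi\omega^n$ on $\partial M$, and
$$\operatorname{Ric}(\omega_{\underline u})=\operatorname{Ric}(\omega)+dd^c\theta-\kappa\,dd^c\underline u\ge-\kappa\,\omega_{\underline u}.$$
So Theorem A applies with $\lambda=-\kappa$.

**(2)** A large multiple $\theta$ of a strictly plurisubharmonic function satisfies $dd^c\theta\ge\pm\operatorname{Ric}(\omega)$. So $\kappa=0$ is allowed.

It remains to exclude constants $S=s>0$. Suppose $u$ solves (1.1) with $\varphi=0$ and $\psi\equiv t$. Then $u$ is smooth. We show that $t$ is bounded above; the constants below do not depend on $t$.

We have $L(G+su/n-\theta)\le0$. By the minimum principle, $G\ge t-C-su/n$. Also $u\le C$. On an interior coordinate ball $\{|z|\le1\}$, choose a fixed potential $\phi$ of $\omega$ such that $U=\phi+u\le-1$. Then
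$$\det(U_{i\bar j})\ge ce^te^{-sU/n}\ge c'e^t|U|^n .$$
Let $\chi=(1-|z|^2)^2$, and let $a>0$ be the minimum of $|U|/\chi$ over the open ball. At a minimum point, $U+a\chi$ has a local maximum. There
$$0<(U_{i\bar j})\le2a\big((1-|z|^2)I-(\bar z_iz_j)\big).$$
This forces $|z|^2<1/2$, so $a<4|U|$ and $\det(U_{i\bar j})\le(8|U|)^n$ at that point. Hence $c'e^t\le8^n$. So (1.1) has no solution for large $t$. ∎

## References

[CaC] L. Caffarelli, X. Cabré, *Fully nonlinear elliptic equations*, AMS Colloq. Publ. 43, 1995.

[CG] L. Caffarelli, C. Gutiérrez, Properties of the solutions of the linearized Monge–Ampère equation, *Amer. J. Math.* 119 (1997).

[CKNS] L. Caffarelli, J. J. Kohn, L. Nirenberg, J. Spruck, The Dirichlet problem for nonlinear second-order elliptic equations II, *Comm. Pure Appl. Math.* 38 (1985).

[CW] A. Chau, B. Weinkove, Monge–Ampère functionals and the second boundary value problem, *Math. Res. Lett.* 22 (2015).

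[CC] X. X. Chen, J. Cheng, On the constant scalar curvature Kähler metrics I, II, *J. Amer. Math. Soc.* 34 (2021); see also arXiv:1712.06697.

[CH] X. X. Chen, W. He, The complex Monge–Ampère equation on compact Kähler manifolds, *Math. Ann.* 354 (2012).

[GT] D. Gilbarg, N. Trudinger, *Elliptic partial differential equations of second order*, Springer, 2001.

[G] B. Guan, The Dirichlet problem for complex Monge–Ampère equations and regularity of the pluri-complex Green function, *Comm. Anal. Geom.* 6 (1998).

[GL] B. Guan, Q. Li, Complex Monge–Ampère equations and totally real submanifolds, *Adv. Math.* 225 (2010).

[HZ] L. Huang, X. Zhang, The Dirichlet problem for complex Monge–Ampère equations with Hölder continuous right-hand sides, arXiv:2611.11173.

[L1] N. Q. Le, Global second derivative estimates for the second boundary value problem of the prescribed affine mean curvature and Abreu's equations, *Int. Math. Res. Not.* (2013).

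[L2] N. Q. Le, $W^{4,p}$ solution to the second boundary value problem of the prescribed affine mean curvature and Abreu's equations, *J. Differential Equations* 260 (2016).

[LZZ] H. Li, L. Zhang, K. Zheng, Calabi flow with bounded $L^p$ scalar curvature, arXiv:2312.05816.

[LS] Z. Lu, R. Seyyedali, Remarks on a result of Chen–Cheng, arXiv:2311.00795.

[Sa] M. V. Safonov, On the classical solution of nonlinear elliptic equations of second order, *Math. USSR Izv.* 33 (1989).

[SS] L. Silvestre, B. Sirakov, Boundary regularity for viscosity solutions of fully nonlinear elliptic equations, *Comm. Partial Differential Equations* 39 (2014).

[TiW] G.-J. Tian, X.-J. Wang, A class of Sobolev type inequalities, *Methods Appl. Anal.* 15 (2008).

[TW] N. Trudinger, X.-J. Wang, Boundary regularity for the Monge–Ampère and affine maximal surface equations, *Ann. of Math.* 167 (2008).

[W] Y. Wang, On the $C^{2,\alpha}$ regularity of the complex Monge–Ampère equations, *Math. Res. Lett.* 19 (2012).

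[X] Y. Xu, Interior Hölder estimate for the linearized complex Monge–Ampère equation, *Calc. Var. Partial Differential Equations* (2024).

[Y] S.-T. Yau, On the Ricci curvature of a compact Kähler manifold and the complex Monge–Ampère equation I, *Comm. Pure Appl. Math.* 31 (1978).
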